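\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}
\newcommand{\DD}{\mathbb D}
\newcommand{\oo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\g}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\newcommand{\Bun}{\operatorname{Bun}}
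\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title[Parabolic strange duality on surfaces]{Parabolic strange duality on surfaces and curves with prescribed multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface and $G$ a simple simply connected group. Attach dominant weights $\lambda_i$ of levels $m_i$ to points $x_i\in X$. We study the sections of the determinant line bundle $\mu(L)$, twisted by the corresponding evaluation bundles, on moduli spaces of $G$-bundles on $X$. For large instanton number we show that they are dual to the sections of a sheaf of level one conformal blocks on the system of curves in $|L|$ with multiplicity at least $m_i$ at $x_i$.

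It follows that the generating function of their dimensions is rational, with denominator given by the dimension of this interpolation problem. When the general such curve is irreducible and has only the prescribed ordinary multiple points, we compute the leading coefficient.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective surface over $\C$ with an ample divisor $H$. Let $G$ be a simple simply connected group and $L$ a nontrivial effective line bundle on $X$. We assume nothing about $K_X$, the irregularity of $X$, or the positivity of $L$. To $L$ corresponds a determinant line bundle $\mu(L)$ on the moduli spaces of $G$-bundles on $X$. For $G=SL_2$ its Euler characteristics on the Gieseker compactifications are the $K$-theoretic Donaldson invariants of \cite{GNY}, and its sections are the subject of Le Potier's strange duality \cite{LP}, \cite{GY}. These spaces of sections were proposed in \cite{LMNS}, \cite{NT} as four-dimensional analogues of conformal blocks.

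On a curve, conformal blocks also depend on dominant weights attached to marked points. The subject of this paper is the dependence on such weights on a surface. We will see that the level of a weight turns into the multiplicity of a curve at the marked point.

\subsection{Parabolic theta functions}
Let $\g$ be the Lie algebra of $G$, $\vartheta$ its highest root and $h$ its dual Coxeter number. A $G$-bundle $E$ on $X$ has \emph{instanton number} $n=c_2(\g_E)/2h$. We call $E$ \emph{good} if $\g_E$ is slope stable and $H^2(X,\g_E)=0$. By adding small instantons, each component of the stack of good bundles gives rise to a \emph{tower} of components $\M_n$, one for each large $n$ (Definition \ref{tower}). We fix any tower. For $G=SL_r$ and $n\gg0$ the moduli space of stable bundles is irreducible \cite[Chap.~9]{HL}, so there is no choice.

Fix distinct points $x_1,\dots,x_k\in X$ and nonzero dominant weights $\lambda_1,\dots,\lambda_k$, of \emph{levels} $m_i:=\langle\lambda_i,\vartheta^\vee\rangle$. Let $\E$ be the vector bundle with fibre $\bigotimes_iV_{\lambda_i}(E_{x_i})$ at $E$. The space of \emph{parabolic theta functions} is
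$$\HH_n:=H^0(\M_n,\mu(L)\otimes\E).$$
By Borel--Weil, it is the space of sections of a line bundle on the moduli space of bundles with flags at the $x_i$. We put
$$U:=H^0\big(X,L\otimes\mm_{x_1}^{m_1}\cdots\mm_{x_k}^{m_k}\big),$$
and denote by $\Pi\subset|L|$ the corresponding linear system.

\subsection{Results on strange duality}
Let $f:\Y\to\Pi$ be the stack of pairs of a curve $C\in\Pi$ and a $G$-bundle on $C$. All members of $\Pi$ are included, also the nonreduced ones. The stack $\Y$ carries the evaluation bundle $\E$ and the level one line bundle $\Theta$ (Lemma \ref{theta}). Restriction of bundles defines $\res:\M_n\times\Pi\to\Y$, and $\res^*\Theta=\mu(L)\boxtimes\oo(n)$.

\begin{Theorem}\label{main}
\begin{enumerate}
\item There are a coherent sheaf $\V$ on $\Pi$ and a section $\sigma$ of $\Theta\otimes\E\otimes f^*\V$ which induces isomorphisms
$$\Hom(\V,\F)\cong H^0(\Y,\Theta\otimes\E\otimes f^*\F)$$
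for all coherent $\F$. In particular the fibre of $\V$ at $C$ is dual to $H^0(\Bun_G(C),\Theta\otimes\E)$.
\item For $n\gg0$ the strange duality map
$$SD_n:\HH_n^\vee\longrightarrow H^0(\Pi,\V(n))$$
defined by $\res^*\sigma$ is an isomorphism.
\item If no curve in $|L|$ has multiplicity at least $m_i$ at $x_i$ for all $i$, then $\HH_n=0$ for $n\gg0$.
\end{enumerate}
\end{Theorem}

\subsection{Results on generating functions}
For a collection $\nu$ of weights of level at most $1$, let $v_g(\nu)$ be the level one Verlinde number in genus $g$.

\begin{Theorem}\label{gen}
Assume $U\ne0$, and let $n_0$ be sufficiently large.
\begin{enumerate}
\item There is a $P\in\Z[t]$ with
$$\sum_{n\ge n_0}\dim\HH_n\;t^n=\frac{P(t)}{(1-t)^{\dim U}},$$
and $P(1)=\dim H^0(\Bun_G(C),\Theta\otimes\E)$ for general $C\in\Pi$.
\item Assume that the general $C\in\Pi$ is irreducible of geometric genus $g$, has an ordinary $m_i$-fold point at each $x_i$, and is smooth elsewhere. Then
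$$P(1)=\sum_{\nu}v_g(\nu)\prod_{i=1}^k\dim\Hom_G\big(V_{\lambda_i},V_{\nu_{i1}}\otimes\dots\otimes V_{\nu_{im_i}}\big),$$
where $\nu=(\nu_{ij})$ runs through the collections of weights of level at most $1$.
\item Let moreover $G=SL_r$. Write $\lambda_i$ as a partition with fewer than $r$ parts, and let $\lambda_i'$ be its transpose. If $r$ divides $\sum|\lambda_i|$, then
$$P(1)=r^g\prod_{i=1}^k\dim S_{\lambda_i'}(\C^{m_i}).$$
\end{enumerate}
\end{Theorem}

The assumption of (2) holds for instance if $\Pi$ is very ample on the blowup of $X$ in the $x_i$. In (3) the order of the pole is exactly $\dim U$, and the transposed partitions of level-rank duality appear. If $r$ does not divide $\sum|\lambda_i|$, the action of the centre forces $\HH_n=0$.

The earlier work closest to ours concerns vector bundles without marked points. On $\PP^2$, Danila \cite{Da}, Abe \cite{Abe} and G\"ottsche--Yuan \cite{GY} prove cases of Le Potier's conjecture in rank $2$ for curves of degree at most $3$, and \cite{GY} also treats some systems on rational ruled surfaces. Yuan \cite{Yu} proves it on $\PP^2$ for $c_1=0$ in every rank $r$ when the degree is at most $3$ or $c_2\le r+1$. G\"ottsche \cite{Go} shows that the rank $2$ generating functions of rational surfaces are rational, and conjectures the denominator $(1-t)^{\chi(L)}$ and the value $P(1)=2^g$ for sufficiently ample $L$. Conjectural formulas for $p_g>0$ are given in \cite{GKW}. The case $k=0$ is allowed in our statements. For example the series $(1+t^2)/(1-t)^{10}$ of \cite{GY} for plane cubics has the form given in Theorem \ref{gen}.

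Our results are asymptotic. We do not obtain an effective bound on $n$, or a formula for the whole polynomial $P$, and we prove nothing about Le Potier's conjecture for small $c_2$.

The proof studies a section near the locus where one instanton shrinks to a point. Degeneration to the boundary is used for strange duality in \cite{Abe}, and adding instantons to remove obstructions goes back to Taubes \cite{Ta} (see also \cite[Chap.~9]{HL}). The differential equation of \S\ref{sward} and the finiteness argument of \S\ref{sfin} are modelled on the Ward identities and finiteness proofs for conformal blocks \cite{TUY}. Lifting rational curves to prove that a fibre is irreducible, as in \S\ref{sres}, is in the spirit of Koll\'ar \cite{Ko}.

\section{Background Material}

Let $SL_2\subset G$ be the subgroup of the root $\vartheta$. Let $\epsilon_1,\epsilon_2$ be the standard basis of $\C^2$, of weights $1,-1$, and let $\ee,\ff$ be the root vectors for $\pm\vartheta$. The coroot $\vartheta^\vee$ defines a grading $\g=\bigoplus_{j=-2}^2\g_j$ with $\g_2=\C\ee$ and $\dim\g_1=2h-4$. The orbit of $[\ee]$ in $\PP(\g)$ is a flag variety. For a bundle $E$ on $X$ we denote by $P_E\to X$ the associated bundle of these flag varieties, and by $\oo(-1)$ its tautological line bundle. We identify $\g$ with its dual and write $K=K_X$. We glue bundles along formal neighbourhoods without further comment (see \cite{MB}).

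\subsection{Bundles on smooth curves}
For a projective curve $C$ let $\DD$ be the line bundle on $\Bun_G(C)$ with fibre
$$\det R\Gamma(C,\g_Q)^{-1}\otimes\det R\Gamma(C,\g\otimes\oo_C)$$
at $Q$. If $C$ is smooth and connected of genus $g$, we use the following standard facts (see \cite{LS}, \cite{So}, \cite{Te}, \cite{TUY}).
\begin{enumerate}
\item[(C1)] $\Bun_G(C)$ is smooth, connected and simply connected. Its Picard group is generated by a line bundle $\Theta$ with $\Theta^{2h}=\DD$.
\item[(C2)] For weights $\nu_j$ at distinct points $p_j$, the space of sections of $\Theta\otimes\bigotimes V_{\nu_j}(Q_{p_j})$ is zero unless all $\nu_j$ have level at most $1$. In that case it has dimension $v_g(\nu)$. Without marked points it is nonzero. For $G=SL_r$ and $V_{\nu_j}=\Lambda^{a_j}\C^r$ with $r\mid\sum a_j$, its dimension is $r^g$.
\item[(C3)] Consider the sections of $\Theta$ on the stack of bundles with formal trivializations at the $p_j$, which depend only on finite jets of the trivializations. The loop groups at the $p_j$ act on this space at level one, and the action of an algebraic subgroup $SL_2$ is locally finite.
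\end{enumerate}

\subsection{Bundles on divisors}
We need some of this for arbitrary effective divisors on $X$; compare \cite{BF}. Simply connected will mean that all finite \'etale covers are trivial.

\begin{Lemma}\label{simply}
Let $C=C'+B$, with $C'$ an effective or zero divisor and $B$ an integral curve. Then $\Bun_G(C)\to\Bun_G(C')$ is smooth and surjective, with irreducible simply connected fibres. Hence $\Bun_G(C)$ is smooth, irreducible and simply connected.
\end{Lemma}

\begin{proof}
The map is smooth because $H^2$ vanishes on a curve. If $B\subset C'$, the ideal $\oo_B(-C')$ of $C'$ in $C$ has square zero. Each fibre is then the quotient of an affine space by a vector group.

Otherwise a fibre is the stack of bundles on $B$ trivialized along the finite scheme $B\cap C'$. Choose a larger finite subscheme of $B$ whose ideal is also an ideal on the normalization $\widetilde B$. The stack of bundles trivialized along this subscheme is a torsor over our fibre under a connected group. It is also a torsor over $\Bun_G(\widetilde B)$ under $G(R)$ for an Artin ring $R$, and this group is connected and simply connected. Now apply (C1). The last statement follows by induction.
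\end{proof}

\begin{Lemma}\label{theta}
On the stack $\Y_L$ of $G$-bundles on the curves of $|L|$ there is a line bundle $\Theta$ with $\Theta^{2h}=\DD$, which is trivial along the section given by the trivial bundles. It has a nonzero section on every fibre $\Bun_G(C)$.
\end{Lemma}

\begin{proof}
Let $C=\sum b_jC_j$ with $C_j$ integral. In the Grothendieck group of coherent sheaves, $\oo_C$ equals $\sum b_j\oo_{\widetilde C_j}$ up to points, and $\det\g$ is trivial. Thus $\bigotimes\Theta_{\widetilde C_j}^{b_j}$ is a $2h$-th root of $\DD$ on $\Bun_G(C)$. It has a nonzero section by (C2). By Lemma \ref{simply}, a root rigidified at the trivial bundle is unique up to unique isomorphism.

The same applies to the geometric generic fibre over $|L|$, so the root descends to the generic fibre. Extend it to a line bundle $\Theta$ on the smooth stack $\Y_L$, and twist by some $\oo(a)$ to make it trivial along the section. All fibres are integral, so $\Theta^{2h}\otimes\DD^{-1}$ is pulled back from $|L|$. It is therefore trivial.
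\end{proof}

\subsection{Determinant line bundles}
Let $\B$ be the stack of good bundles on $X$. It is smooth, and its automorphism groups equal the centre of $G$. For $0\ne s\in H^0(L)$ let $C_s$ be the divisor of $s$, and let $\res_s:\B\to\Bun_G(C_s)$ be the restriction map. The resolution of $\oo_{C_s}$ identifies $\res_s^*\DD$ with
\begin{equation}\label{DL}
\DD_L:=\det R\Gamma(X,\g_E)^{-1}\otimes\det R\Gamma(X,\g_E\otimes L^{-1}),
\end{equation}
up to a constant line. By Riemann--Roch this identification is homogeneous of degree $2hn$ in $s$. Hence the pullback of $\Theta$ to $\B\times|L|$ has the form $\mu(L)\boxtimes\oo(n)$, and this defines $\mu(L)$. We get isomorphisms
$$\iota_s:\res_s^*\Theta\to\mu(L),$$
homogeneous of degree $n$ in $s$, whose $2h$-th powers are the identifications above. For $G=SL_r$ this is the usual $\mu(L)$.

\section{Adding an instanton}

\subsection{Modifications on the blowup}
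Let $\pi:\widehat X_x\to X$ be the blowup in $x$, with exceptional curve $Z$. Let $E$ be a bundle on $X$ with a formal trivialization at $x$. We glue $E|_{X\setminus x}$ to the $G$-bundle induced from $\oo(Z)\epsilon_1\oplus\oo(-Z)\epsilon_2$ near $Z$, and call the result $\widehat E$ a \emph{modification} of $E$ at $x$. Near $Z$ we have $\g_{\widehat E}=\bigoplus\g_j(jZ)$. Therefore near $x$
\begin{equation}\label{push}
\pi_*\g_{\widehat E}=(\g_{\ge0}\otimes\oo)\oplus(\g_{-1}\otimes\mm_x)\oplus(\g_{-2}\otimes\mm_x^2),\qquad R^1\pi_*\g_{\widehat E}=\C.
\end{equation}
So $\g_E-R\pi_*\g_{\widehat E}$ has length $(2h-4)+3+1=2h$, and the instanton number goes up by one.

The changes of trivialization which preserve $\widehat E$ form the connected subgroup of $G(\widehat\oo_x)$ with Lie algebra $\pi_*\g_{\widehat E}$. Hence the modifications of $E$, for all $x$, form an affine bundle
$$D_E\to P_E,\qquad\widehat E\mapsto(x,[\ee]),$$
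with fibre $\g_{-2}\otimes\mm_x/\mm_x^2$.

Let $\widehat\B$ be the stack of pairs $(x,\widehat E)$, where $\widehat E$ is either the pullback to $\widehat X_x$ of a good bundle, or a modification of a good bundle.

\begin{Lemma}\label{divisor}
$\widehat\B$ is a smooth open substack of the stack of all pairs of a point $x$ and a bundle on $\widehat X_x$. The modifications form a smooth divisor with complement $\B\times X$. This divisor is a fibre bundle over $\B\times X$, and its fibre over $E\in\B$ is $D_E$.
\end{Lemma}

\begin{proof}
By Serre duality, $H^2(\g_{\widehat E})$ and $H^2(\g_{\widehat E}(-Z))$ are dual to subspaces of $H^0(X\setminus x,\g_E\otimes K)=0$. So the stack of all pairs is smooth at $\widehat E$, and so is the restriction map to $Z$. In $\Bun_G(\PP^1)$ the trivial bundle and the bundle of type $\vartheta^\vee$ form an open substack, in which the second is a smooth divisor. For these two types $H^1(Z,\g_{\widehat E}(-jZ))=0$ for $j\ge1$, so the restriction to $Z$ determines the bundle on the formal neighbourhood of $Z$. Thus all nearby bundles are pullbacks or modifications of some $E'$.

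These $E'$ are good. Indeed $H^0(\g_{E'}\otimes K)$ is dual to $H^2(\g_{\widehat E'}(-Z))$, which vanishes by semicontinuity. By Mehta--Ramanathan, $\g_E$ is stable on a smooth curve in some $|bH|$ avoiding $x$. This is an open condition, and it implies stability on $X$.

Finally, the smooth stack of good bundles with a modification maps to the divisor bijectively on objects and automorphisms. It is therefore isomorphic to it.
\end{proof}

\begin{Definition}\label{tower}
Let $\M_n$ be a component of $\B$ with instanton number $n$. The modifications of its members form an irreducible divisor $\D\subset\widehat\B$. Thus there is a unique component $\M_{n+1}$ such that
$$\widehat\M_{n+1}:=(\M_{n+1}\times X)\cup\D$$
is open and connected in $\widehat\B$. The sequence $\M_n,\M_{n+1},\dots$ is called a \emph{tower}.
\end{Definition}

Lemma \ref{divisor} holds, with the same proof, for modifications at $N$ distinct points, and then gives $N$ transversal divisors. Leaving them one at a time, we see that the pullbacks near an $N$-fold modification of $E\in\M_n$ come from $\M_{n+N}$.

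\subsection{The local model}
For elements $z,w,t$ of a ring, let $F(z,w,t)$ be the module with generators $f_1,f_2,f_3$ and relation
$$zf_1+wf_2+tf_3=0.$$
Outside $z=w=t=0$ it is an $SL_2$-bundle. On $t=0$ it is trivialized by
\begin{equation}\label{triv}
f_3=\epsilon_1,\qquad f_1=w\epsilon_2,\qquad f_2=-z\epsilon_2.
\end{equation}
In general it has the bases $(f_3,-f_2/z)$ on $z\ne0$ and $(f_3,f_1/w)$ on $w\ne0$, with transition function
\begin{equation}\label{trans}
\exp(-t\,\ee/zw).
\end{equation}

\begin{Lemma}\label{model}
Let $R$ be a power series ring over $\C$. Let $\Spec R\to\widehat\B$ send the closed point to the modification defined by a given trivialization. Let $z,w$ be formal coordinates centred at the point $x\in X(R)$ which is blown up. Then there is an equation $t\in R$ of the pullback of $\D$, such that over $R[[z,w]]$ the family is induced from $F(z,w,t)$ outside $z=w=t=0$. At the closed point \eqref{triv} is the given trivialization.
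\end{Lemma}

\begin{proof}
On the blowup write $(z,w)=\varsigma\cdot(z_1,w_1)$, where $\varsigma$ is the equation of $Z$. The cokernel of
$$(z_1,w_1,t):\oo(Z)\to\oo^2\oplus\oo(Z)$$
is a bundle extending $F(z,w,t)$. It equals $\oo(Z)\oplus\oo(-Z)$ for $t=0$, and is trivial on $Z$ for $t\ne0$. By \eqref{trans} its Kodaira--Spencer class is nonzero, so it spans the space $R^1\pi_*\g_{\widehat E}$ of \eqref{push}. The induced family of $G$-bundles is therefore versal. The claim follows from Grothendieck's existence theorem.
\end{proof}

\subsection{Two vanishing results}

\begin{Lemma}\label{kill}
Let $E$ be any $G$-bundle and $C$ an effective divisor. A general modification of $E$ at $N\gg0$ points deforms to the pullback of a bundle $E'$ with $E'|_C\cong E|_C$ and $H^2(\g_{E'}(-C))=0$.
\end{Lemma}

\begin{proof}
Let $\widehat E$ lie over general points $p_1,\dots,p_N\in P_E$, with exceptional curves $Z_j$. The dual of $H^2(\g_{\widehat E}(-C-Z_i))$ consists of the sections of $\g_E\otimes K(C)$ which, as sections of $\oo(1)\otimes K(C)$ on $P_E$, vanish at all $p_j$ with $j\ne i$. For $N\gg0$ it is zero for every $i$. So the deformations of $\widehat E$ which are trivial along $C$ are unobstructed, and those which remain nontrivial on $Z_i$ form a divisor. Take a general deformation.
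\end{proof}

The condition $H^2(\g_{E'}(-C))=0$ implies that restriction to $C$ is smooth at $E'$. Take for $C$ a smooth curve of genus at least $2$ in some $|bH|$. By Narasimhan--Seshadri a general $G$-bundle on $C$ has stable adjoint bundle. Hence good bundles, and with them towers, exist. We also see that
$$\M_n':=\{E\in\M_n\mid H^2(\g_E\otimes L^{-1})=0\}$$
is nonempty for $n\gg0$.

\begin{Lemma}\label{cusp}
Let $A$ be a line bundle on $X$. For $n\gg0$ and very general $E\in\M_n$ we have $H^0(P_E,(\oo(1)\otimes A)^j)=0$ for all $j\ge1$.
\end{Lemma}

\begin{proof}
Put $V=V_{j\vartheta}^\vee$, so that the space in question is $H^0(X,V(E)\otimes A^j)$. Fix $E_0$ in the tower. By semicontinuity it suffices to find, for all large $N$, an $N$-fold modification $\widehat E$ of $E_0$ with $H^0(V(\widehat E)\otimes A^j)=0$ for all $j\ge1$.

Such a section is a section $\phi$ of $V(E_0)\otimes A^j$, whose component of weight $-b$ vanishes to order $b$ at each modified point. Near the corresponding point of $P_{E_0}$ it is the function $\phi(\exp(\eta)\ee^j)$, with $\eta\in\g_{<0}$. The part of degree $i$ in $\eta$ involves only components of $\phi$ of weight at most $2i-2j$. Since $i+\max(0,2j-2i)\ge j$, the section has multiplicity at least $j$ at that point.

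Let $d=\dim P_{E_0}$, and let $A_0$ be very ample on $P_{E_0}$. Let $\Xi$ be the intersection of $d$ general members of $|bA_0|$. Its $b^dA_0^d$ points have distinct images in $X$, and we modify at a set containing $\Xi$. Intersecting $d-1$ general members of the span of these divisors gives irreducible curves through $\Xi$, which cover a dense subset. So $\phi\ne0$ would imply
$$jb^{d-1}(\oo(1)\otimes A)\cdot A_0^{d-1}\ge jb^dA_0^d.$$
This fails for large $b$, independently of $j$.
\end{proof}

\section{Restriction to the boundary}

\subsection{The line bundle}

\begin{Lemma}\label{bdry}
The pullback of $\mu(L)$ to $\M_{n+1}\times X$ extends to a line bundle $\widehat\mu$ on $\widehat\M_{n+1}$, whose restriction to $\D$ is the pullback of $\mu(L)\boxtimes L$ from $\M_n\times X$. Where $s(x)\ne0$, the map $\iota_s$ extends to an isomorphism $\res_s^*\Theta\to\widehat\mu$, which restricts to $\iota_s\otimes s(x)$ on $\D$.
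\end{Lemma}

\begin{proof}
Formula \eqref{DL}, applied on $\widehat X_x$, extends $\DD_L$ to $\widehat\M_{n+1}$. Where $s(x)\ne0$, this extension is identified with $\res_s^*\Theta^{2h}$. So there is an extension $\widehat\mu$ with $\widehat\mu^{2h}=\DD_L$, and $\iota_s$ extends as claimed.

On $\D$ the quotient of the maps $\iota_s$ for $n+1$ and for $n$ is a rational section $\phi(s)$ of $\widehat\mu\otimes\mu(L)^{-1}$, of degree one in $s$. Its $2h$-th power is the determinant of multiplication by $s$ on $\g_E-R\pi_*\g_{\widehat E}$. This virtual sheaf is supported at $x$ and has length $2h$. Thus $\phi(s)$ and $s(x)$ have the same divisor. Their quotient has degree zero in $s$, so it is independent of $s$, and it gives the required isomorphism.
\end{proof}

\subsection{Leading forms}
Put $\Gamma=\{x_1,\dots,x_k\}$ and $X^\circ=X\setminus\Gamma$. Let $\M_n^\#\to\M_n$ be the $G^k$-torsor of trivializations along $\Gamma$. We define $\D^\#\subset\widehat\M^\#_{n+1}$ in the same way over the locus $x\in X^\circ$. Then
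$$\HH_n=\Big(\HH_n^\#\otimes\bigotimes V_{\lambda_i}\Big)^{G^k},\qquad\HH_n^\#:=H^0(\M_n^\#,\mu(L)).$$

Fix $E\in\M_n^\#$ and a basis of the fibre of $\mu(L)$ at $E$. Let $D_E^\circ\to P_E^\circ$ be the part of $D_E\to P_E$ over $X^\circ$. Put $\A=\g_E\otimes I_\Gamma$, so that $T:=H^1(X,\A)$ is the tangent space at $E$. The spaces $W_x=\Ext^1(I_x,\A)$ form a vector bundle on $X^\circ$, with an exact sequence
\begin{equation}\label{W}
0\to T\otimes\oo\to W\to\g_E\otimes K^{-1}\to0.
\end{equation}
Concretely, $W_x$ consists of the classes in $H^1(X\setminus x,\A)$ whose image in the local cohomology $H^2_x(\A)$ is killed by $\mm_x$. On $P_E^\circ$ let $\N\subset W$ be the preimage of $\oo(-1)\otimes K^{-1}$. The direct image of $\N^\vee$ on $X^\circ$ is $W^\vee$.

By Serre duality $T^\vee=\Ext^1(\A,K)$. This space embeds in $H^1(X^\circ,\g_E\otimes K)$, because $K$ has depth $2$ along $\Gamma$.

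\begin{Lemma}\label{lift}
Let $A$ be a line bundle on $X$. If $\sum\xi_j\otimes s_j\in T^\vee\otimes H^0(A)$ lifts to a section of $W^\vee\otimes A$, then $\sum s_j\xi_j=0$ in $H^1(X^\circ,\g_E\otimes K\otimes A)$.
\end{Lemma}

\begin{proof}
Let $I\subset\oo_{X\times X^\circ}$ be the ideal of the diagonal. Relative duality and $\Hom(\A,K)=0$ give
$$H^0(W^\vee\otimes A)=\Ext^1\big(\mathrm{pr}_1^*\A,\;I\otimes(K\boxtimes A)\big).$$
The image of such a class in $\Ext^1(\mathrm{pr}_1^*\A,K\boxtimes A)=T^\vee\otimes H^0(A)$ restricts to zero on the diagonal.
\end{proof}

\begin{Proposition}\label{lead}
The normal bundle of $D_E^\circ$ in $\widehat\M^\#_{n+1}$ is the pullback of $\N$. Every $\theta\in\HH^\#_{n+1}$ extends to a section of $\widehat\mu$ on $\widehat\M^\#_{n+1}$. If it vanishes to order $b$ along $D_E^\circ$, its leading form is the pullback of an element of $H^0(P_E^\circ,\Sym^b\N^\vee\otimes L)$.
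\end{Proposition}

\begin{proof}
Restricting first order deformations to $X\setminus x$ gives a Kodaira--Spencer map from the tangent space at a point of $D_E^\circ$ to $H^1(X\setminus x,\A)$. On the tangent space of $\D^\#$ it is the differential of $\D^\#\to\M_n^\#$. By Lemma \ref{model} and \eqref{trans}, a vector transversal to $\D^\#$ goes to a class whose image in $H^2_x$ is a nonzero multiple of $\ee/zw$. This proves the first claim.

Let $\gamma:\Spec\C[[t]]\to\widehat\M^\#_{n+1}$ be an arc transversal to $\D^\#$ at $p\in D_E^\circ$, written as in Lemma \ref{model}. For $c_1,c_2\in\C$ we have
$$zf_1+wf_2+tf_3=(z+c_1t)f_1+(w+c_2t)f_2+t(f_3-c_1f_1-c_2f_2).$$
So we may blow up the ideal $(z+c_1t,w+c_2t)$ instead. We get a second transversal arc $\gamma'$, with the same bundle on $X\times\Spec\C[[t]]$ outside the point $(x,0)$. Its closed point is the modification in which $\epsilon_1$ is replaced by $\epsilon_1+(c_2z-c_1w)\epsilon_2$. This is an arbitrary point of the fibre of $D_E\to P_E$ through $p$.

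The two arcs have the same normal vector in $\N$. Identifying $\widehat\mu$ with $\res_s^*\Theta$ for some $s$ with $s(x)\ne0$, we also have $\gamma^*\theta=\gamma'^*\theta$. Therefore the leading Laurent coefficient of $\theta$ along $\D^\#$ is constant on the fibres of $D_E\to P_E$. A pole of order $b>0$ would thus give, for general $E$, a nonzero section of $\oo(-b)$ on a flag variety. So $\theta$ is regular. The same comparison of arcs shows that the leading form along $D_E^\circ$ is constant on these fibres.
\end{proof}

In particular $\theta|_{\D^\#}$ is constant on the fibres over $\M_n^\#\times X^\circ$. We obtain $G^k$-equivariant maps
$$\rho:\HH^\#_{n+1}\to\HH^\#_n\otimes H^0(X,L).$$
The iterate $\rho^2$ is symmetric in the two factors $H^0(L)$. Indeed, on the stack of bundles on the blowup in two points $x,y$, a section $\theta\in\HH^\#_{n+2}$ is regular at the generic points of both divisors, hence everywhere. Both $\rho^2\theta(E;x,y)$ and $\rho^2\theta(E;y,x)$ are its value at a modification of $E$ at $x$ and $y$. Here we again identify the line bundles with $\res_s^*\Theta$, for an $s$ not vanishing at $x,y$.

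\subsection{Levels and multiplicities}
We now let the instanton run into a marked point.

\begin{Proposition}\label{mult}
$\rho$ maps $\HH_{n+1}$ into $\HH_n\otimes U$.
\end{Proposition}

\begin{proof}
Let $\theta\in\HH_{n+1}$ and $E\in\M_n$. Then $\rho\theta(E)$ is a section of $L$ with values in the vector space $\E_E$. Suppose that it has order $b<m_i$ at $x_i$, and let $v\ne0$ be its leading form.

Choose a formal trivialization of $E$ at $x_i$, and consider the resulting modification. Choose a formal slice $\Spec R\to\widehat\M_{n+1}$ through it, with $R=\C[[z_0,w_0,t]]$. We require that $(z_0,w_0)$ are the coordinates of the point blown up, centred at $x_i$, that $t$ is as in Lemma \ref{model}, and that $t=0$ maps into $D_E$. Over the punctured spectrum of $R$, the fibre of the family at $x_i$ is induced from $F=F(-z_0,-w_0,t)$. The section $\theta$ is regular there by Proposition \ref{lead}.

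Under $SL_2$ the module $V_{\lambda_i}$ is a sum of symmetric powers $\Sym^j\C^2$, and the largest $j$ is $m_i$. The resolution
$$0\to\Sym^{j-1}R^3\to\Sym^jR^3\to\Sym^jF\to0$$
shows that $\Sym^jF$ has depth at least $2$. So its sections on the punctured spectrum are polynomials in $f_1,f_2,f_3$ with coefficients in $R$. Restrict such a section to $t=0$. By \eqref{triv} the coefficient of $\epsilon_2^j$ lies in $(z_0,w_0)^j$.

Over $t=0$, the trivialization \eqref{triv} differs from the chosen one by an element of $G(\C[[z_0,w_0]])$ equal to the identity at the origin. This does not change leading forms. Since $b<m_i$, it follows that the component of $v$ of $\vartheta^\vee$-weight $-m_i$ in the factor $V_{\lambda_i}$ is zero. The trivialization was arbitrary, so the same holds for all $G$-translates of $v$ in this factor. As $V_{\lambda_i}$ is irreducible, $v=0$, a contradiction.
\end{proof}

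\subsection{Finiteness}\label{sfin}

\begin{Proposition}\label{finite}
For $n\gg0$ the map $\rho$ is injective on $\HH^\#_{n+1}$, and this space is finite dimensional.
\end{Proposition}

\begin{proof}
Put $m=L\cdot H$. This bounds the multiplicities of the components of the curves in $|L|$. Choose $E$ as in Lemma \ref{cusp}, for $A=K\otimes L^{m+1}$. The kernel of $\Sym^b\N^\vee\to\Sym^bT^\vee\otimes\oo$ is filtered by sums of line bundles $(\oo(1)\otimes K)^j$ with $j\ge1$. Sections of these and of their twists by powers of $L$ extend from $P_E^\circ$ to $P_E$, and $L$ is effective. Hence the maps
\begin{equation}\label{inj}
H^0(P_E^\circ,\Sym^b\N^\vee\otimes L^c)\to\Sym^bT^\vee\otimes H^0(L^c),\qquad1\le c\le m+1,
\end{equation}
are injective for all $b$. Thus the leading form of a nonzero $\theta$ stays nonzero on $\D^\#$, and $\rho$ is injective.

Let $J^b$ be the image of \eqref{inj} for $c=1$, and put $J=\bigoplus J^b$. Filtering $\HH^\#_{n+1}$ by the order along $D_E^\circ$, we see that it suffices to show $\dim J<\infty$. Since $T\otimes\oo\subset\N$, the space $J$ is closed under differentiation by $T$. So its graded dual is a quotient of the $\Sym T$-module $\Sym T\otimes H^0(L)^\vee$. If $\dim J=\infty$, this module has a nonzero fibre at some $0\ne\xi\in T^\vee$. Dually, there is an $s\ne0$ with $\xi^b\otimes s\in J^b$ for all $b$.

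Let $\phi_b$ be the lift of $\xi^b\otimes s$. By \eqref{inj} with $c=m+1$, we have $\phi_1^{m+1}=s^m\phi_{m+1}$. If $s$ has order $a\le m$ along a prime divisor, then $\phi_1$ has order at least $ma/(m+1)>a-1$ along it. So $\phi_1/s$ is regular, and it is a lift of $\xi$ to $W^\vee$. Lemma \ref{lift} with $A=\oo$ gives $\xi=0$, a contradiction.
\end{proof}

\subsection{A differential equation}\label{sward}
Let $E\in\M_n^\#$, $0\ne s\in U$ and $a\in H^1(\g_E\otimes L^{-1})$. The pair $(s,a)$ defines a first order deformation of $E$ which is trivialized along $C_s\supset\Gamma$. Its class is $sa\in T$, and $\iota_s$ trivializes $\mu(L)$ along it. We can therefore differentiate a section $\theta$ of $\mu(L)$ along this deformation, and we denote the result by $\nabla_{s,a}\theta$. It is regular and homogeneous of degree one in $s\in U\setminus0$, hence linear in $s$. If $\theta(E)=0$, then $\nabla_{s,a}\theta=d\theta(sa)$.

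\begin{Proposition}\label{ward}
Let $s_j$ be a basis of $U$, and let $\theta\in\HH^\#_{n+1}$ satisfy $\rho\theta=\sum\theta_j\otimes s_j$. Then at every point over $\M_n'$, and for every $a$, we have
$$\sum_j\nabla_{s_j,a}\theta_j=0.$$
\end{Proposition}

\begin{proof}
The spaces $H^1(\g_E\otimes L^{-1})$ form a vector bundle on $\M_n'$, so we may assume that $E$ is general. By Lemma \ref{theta} there is a nonzero section $\psi_j$ of $\Theta$ on $\Bun_G(C_{s_j})$. Let $\psi_{j,n}\in\HH_n^\#$ be its pullback. By Lemma \ref{bdry} we have $\rho\psi_{j,n+1}=\psi_{j,n}\otimes s_j$, and clearly $\nabla_{s_j,a}\psi_{j,n}=0$. So the claim holds for $\psi_{j,n+1}$.

As $\res_{s_j}$ is smooth on $\M_n'$, we have $\psi_{j,n}(E)\ne0$. After subtracting a linear combination of the $\psi_{j,n+1}$ from $\theta$, we may thus assume $\theta_j(E)=0$ for all $j$. Then $\theta$ vanishes along $D_E^\circ$. By Proposition \ref{lead}, its linear term is a section of $W^\vee\otimes L$ lifting $\sum d\theta_j\otimes s_j$.

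The functional $a\mapsto\sum d\theta_j(s_ja)$ is an element of $H^1(X,\g_E\otimes K\otimes L)$. By Lemma \ref{lift} it restricts to zero on $X^\circ$. This restriction map is injective, so the functional is zero.
\end{proof}

\section{Strange duality}

\subsection{Restriction to a curve}\label{sres}

\begin{Proposition}\label{conn}
Let $C$ be an effective divisor such that $\M_n\to\Bun_G(C)$ is dominant. Then the general fibre of $\M_{n+1}\to\Bun_G(C)$ is irreducible, and the image of this map meets every prime divisor.
\end{Proposition}

\begin{proof}
We use induction on $C$, starting from $C=0$. Write $C=C'+B$, with $B$ integral of multiplicity $m$ in $C$.

\emph{Lines.} Let $p\in B$ be a smooth point of $C_{\rm red}$, and choose formal coordinates at $p$ with $C=\{w^m=0\}$. Let $Q$ be a bundle on $C$ with a formal trivialization at $p$. Regluing it at $p$ by
$$\exp(c\,w^{m-1}z^{-1}\ee),\qquad c\in\C,$$
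gives a map $\mathbb A^1\to\Bun_G(C)$, which we call a \emph{line} through $Q$. It is a line through each of its points, and it is constant on $C'$. The tangent vectors of the lines through $Q$ span the image of $H^1(B,\g_Q(-C'))$ in $H^1(C,\g_Q)$. Indeed the conjugates of $\ee$ span $\g$, so a section of $\g_Q\otimes\omega_B(C')$ orthogonal to all these vectors vanishes at a general point of $B$.

Let $\Delta$ be a prime divisor dominating $\Bun_G(C')$. At its general point it is transversal to the fibre, hence to some line. Moving the point in $\Delta$, we obtain:
\begin{enumerate}
\item[$(*)$] The lines meeting $\Delta$ transversally at a general point sweep out a dense subset of $\Bun_G(C)$.
\end{enumerate}

\emph{Lines as limits.} Take $E\in\M_n$ and a line through $E|_C$, and extend its trivialization to a formal trivialization of $E$ at $p$. Choose a slice $\Spec\C[[\tau,t]]\to\widehat\M_{n+1}$ through the corresponding modification, such that the point $(0,\tau)$ is blown up, $t=0$ maps into $D_E$, and the local model is $F(z,w-\tau,t)$. Pull it back to
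$$S=\Spec\C[c][[\tau]]\qquad\text{by}\quad t=c\tau^m.$$
Restricting the family gives a bundle on $C\times S$ outside $\{p\}\times\{\tau=0\}$. On $C\times S$ we have $\tau^m=(\tau-w)q$, where $q=\sum_{i<m}\tau^iw^{m-1-i}$. So the defining relation becomes
$$zf_1+(w-\tau)(f_2-cqf_3)=0.$$
Hence $f_3$ and $-(f_2-cqf_3)/z=f_1/(w-\tau)$ form a basis on the punctured formal neighbourhood of $\{p\}\times\{\tau=0\}$. We use it to extend the bundle, and obtain a morphism $S\to\Bun_G(C)$. For $\tau=0$ the basis is
$$\epsilon_1,\qquad\epsilon_2+c\,w^{m-1}z^{-1}\epsilon_1.$$
So the restriction to $\tau=0$ is the given line. On $c\tau\ne0$ the morphism factors through $\M_{n+1}$.

\emph{Divisors.} If a prime divisor $\Delta$ does not dominate $\Bun_G(C')$, then by Lemma \ref{simply} it is the preimage of a prime divisor, and we use induction. Otherwise $(*)$ gives a line through some $E|_C\notin\Delta$ which meets $\Delta$. The pullback of $\Delta$ to $S$ then has a component not contained in $\{c\tau=0\}$. So $\Delta$ meets the image of $\M_{n+1}$.

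\emph{Fibres.} The map $\M_{n+1}\to\Bun_G(C)$ is dominant, because this holds on $\D$. Let $\Y'\to\Bun_G(C)$ be the normalization of $\Bun_G(C)$ in $\M_{n+1}$. It is a finite irreducible cover, and we have to show that its degree $\delta$ is $1$.

The locus $x\notin C$ in $\widehat\M_{n+1}$ is normal, so it also maps to $\Y'$. By finiteness this map is constant on the connected set $D_E\cap\{x\notin C\}$; let $y(E)$ be its value. The map $y:\M_n\to\Y'$ is dominant, because its composite with $\Y'\to\Bun_G(C)$ is. Since $S$ is normal, $S\to\Bun_G(C)$ lifts to $\Y'$, with value $y(E)$ on $c=0$. Thus every line through $E|_C$ lifts through $y(E)$. Over a general point all $\delta$ points of $\Y'$ have the form $y(E)$. So the cover has $\delta$ distinct sections over every line through a general point.

By $(*)$, no component of the branch divisor dominates $\Bun_G(C')$. By purity the cover is \'etale over a very general fibre of $\Bun_G(C)\to\Bun_G(C')$, and by Lemma \ref{simply} it is trivial there. Hence the general fibre of $\M_{n+1}\to\Bun_G(C')$ has at least $\delta$ components. By induction $\delta=1$.
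\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $n\gg0$, Propositions \ref{mult} and \ref{finite} give injections $\rho:\HH_{n+1}\to\HH_n\otimes U$ of finite dimensional spaces. This proves (3). Now let $U\ne0$, and choose $n_0$ large. As $\rho^2$ is symmetric, the transposes of $\rho$ make $\bigoplus_{n\ge n_0}\HH_n^\vee$ a finitely generated graded module over $\Sym U^\vee$. Let $\V$ be the associated coherent sheaf on $\Pi$. By Serre's theorem the canonical maps
\begin{equation}\label{serre}
\HH_n^\vee\to H^0(\Pi,\V(n))
\end{equation}
are isomorphisms for $n\gg0$. We view \eqref{serre} as a section $\tau_n$ of $\res^*\mathcal G$ on $\M_n\times\Pi$, where $\mathcal G=\Theta\otimes\E\otimes f^*\V$. It remains to show that the $\tau_n$ are the pullbacks of one section $\sigma$, and that $\sigma$ has the property (1).

\emph{The $\tau_n$ are locally constant on fibres.} The map $\res:\M_n'\times\Pi\to\Y$ is smooth, with relative tangent space $H^1(\g_E\otimes L^{-1})$. Let $y_j$ be the coordinates on $U$ dual to a basis $s_j$, and let $\theta^b$, $\theta_b^\vee$ be dual bases of $\HH_n$, $\HH_n^\vee$. On the cone $U\setminus0$ we have $\tau_n=\sum\theta^b\otimes\theta_b^\vee$. Its derivative along a relative tangent vector $a$ is
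$$\sum_{j,b}\nabla_{s_j,a}\theta^b\otimes y_j\theta_b^\vee.$$
Here $y_j\theta_b^\vee\in\HH_{n+1}^\vee$. On $\theta\in\HH_{n+1}$ with $\rho\theta=\sum\theta_j\otimes s_j$ this expression takes the value $\sum\nabla_{s_j,a}\theta_j$. This is zero by Proposition \ref{ward}, applied to the components of $\theta$. So locally in the analytic topology $\tau_n$ is pulled back from $\Y$.

\emph{Descent.} Let $\Y_n\subset\Y$ be the open image of $\M_n'\times\Pi$. Consider the difference of the two pullbacks of $\tau_n$ to the fibre product of $\M_n'\times\Pi$ with itself over $\Y$. Its support avoids the points of $\Y_n$ over which $\res$ has connected fibre. By Proposition \ref{conn} these contain a dense open subset of every $\Bun_G(C)$.

On the other hand, the fibre product is smooth over $\Pi$. So the associated points of the pullback of $\mathcal G$ are generic points of fibres over $\Pi$. A nonempty support would therefore contain a whole component of the fibre over some $C\in\Pi$, and this component dominates $\Bun_G(C)$. Hence the difference is zero, and $\tau_n$ descends to a section $\sigma_n$ of $\mathcal G$ on $\Y_n$.

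By the definition of the module structure, $\rho\tau_{n+1}=\tau_n\otimes\sum y_js_j$. By Lemma \ref{bdry} this says that $\tau_{n+1}$ restricts to $\tau_n$ on the locus $x\notin C$ of $\D\times\Pi$, as sections of the pullback of $\mathcal G$. So $\sigma_n$ and $\sigma_{n+1}$ agree on the overlap. A section of $\mathcal G$ is determined by its restriction to an open set which is dense in every fibre. Thus the $\sigma_n$ glue to a section on $\bigcup\Y_n$.

By Proposition \ref{conn}, every prime divisor of $\Bun_G(C)$ contains the restriction of a bundle in the tower. By Lemma \ref{kill} it meets some $\Y_n$. So the complement of $\bigcup\Y_n$ has codimension at least $2$ in every fibre of $f$. As $f$ is smooth, $\mathcal G$ has depth at least $2$ along this complement. The section therefore extends to a section $\sigma$ on $\Y$, and $\res^*\sigma=\tau_n$ for all $n\ge n_0$. This proves (2).

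\emph{The universal property.} Let $\sigma'$ be a section of $\Theta\otimes\E\otimes f^*\F$. Its pullbacks give maps $\HH_n^\vee\to H^0(\F(n))$. By Lemma \ref{bdry} they form a homomorphism of graded modules. This defines $\phi:\V\to\F$ with $\res^*\phi(\sigma)=\res^*\sigma'$, and $\phi$ is unique with this property. Then $\phi(\sigma)=\sigma'$ on $\Y_n$, hence on $\Y$. This proves (1).\qed

\begin{Remark}
The section $\res^*\sigma$ is defined for all bundles on $X$, stable or not. So for $n\gg0$ the space $\HH_n$ is unchanged if $\M_n$ is replaced by any smooth connected open substack of $\Bun_G(X)$ containing it. By (1), $\V$ depends neither on $H$ nor on the tower.
\end{Remark}

\section{Generating functions}

Part (1) of Theorem \ref{gen} follows from Theorem \ref{main}. Indeed the Hilbert series of a coherent sheaf on $\Pi$ has the stated form, and $P(1)$ is its generic rank. For (2) and (3) we compute the general fibre of $\V$.

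\subsection{Ordinary multiple points}
Let $C$ be as in (2). Let $p_{ij}$, for $1\le j\le m_i$, be the points of the normalization $\widetilde C$ over $x_i$, and let $\mathcal R$ be the space of (C3) for these points. Let $\oo_i$ be the completed local ring of $C$ at $x_i$, and $\widetilde\oo_i$ its normalization. Bundles on $C$ trivialized over the $\oo_i$ are the same as bundles on $\widetilde C$ trivialized over the $\widetilde\oo_i$. Therefore
\begin{equation}\label{hom}
H^0(\Bun_G(C),\Theta\otimes\E)=\Hom_{\prod G(\oo_i)}\Big(\bigotimes V_{\lambda_i}^\vee,\;\mathcal R\Big).
\end{equation}
Let $\mathcal R_0\subset\mathcal R$ be the subspace of sections which depend only on the values of the trivializations at the points $p_{ij}$.

\begin{Lemma}\label{ground}
Every homomorphism in \eqref{hom} takes values in $\mathcal R_0$.
\end{Lemma}

\begin{proof}
Let $v$ be the image of the highest weight vector. It suffices to show $v\in\mathcal R_0$. Fix $i$, and choose generators $z,w$ of the maximal ideal $\mm\subset\oo_i$ such that $z$ is a uniformizer on every branch. The vector $v$ is killed by $\g\otimes\mm$, and it has weight $m_i$ for $\vartheta^\vee$. We have to show that it is killed by $\g\otimes z\widetilde\oo_i$.

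For small $c$ the function $\zeta=z+cw$ is a uniformizer on every branch. The elements $\ff\otimes\zeta$ and $\ee\otimes\zeta^{-1}$ generate an $\mathfrak{sl}_2$. Each of the $m_i$ branches has level one, so the coroot acts as $m_i-\vartheta^\vee$. Thus $v$ is a highest weight vector of weight zero for this $\mathfrak{sl}_2$. By local finiteness, $(\ee\otimes\zeta^{-1})v=0$.

Expanding in $c$, we see that $v$ is killed by $\ee\otimes z^{-1}(w/z)^b$ for all $b\ge0$. Taking brackets with $\vartheta^\vee\otimes z^a$ for $a\ge1$, it is also killed by $\ee\otimes z^{a-1}(w/z)^b$. The branches have distinct tangents, so $z$ and $w/z$ generate $\widetilde\oo_i$ topologically. Hence $v$ is killed by $\ee\otimes z^{-1}\widetilde\oo_i$.

Taking two more brackets with $\g\otimes z$, we find that $v$ is killed by $[\g,[\g,\ee]]\otimes z\widetilde\oo_i$. The space $[\g,\ee]$ contains $\vartheta^\vee$, $\g_1$ and $\g_2$. So $[\g,[\g,\ee]]$ contains $\g_j$ and $[\g_j,\g_{-j}]$ for all $j\ne0$. These span a nonzero ideal, hence $\g$.
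\end{proof}

\subsection{Proof of Theorem \ref{gen}}
By the Peter--Weyl theorem and (C2), as a module over one copy of $G$ for each point $p_{ij}$,
$$\mathcal R_0=\bigoplus_\nu\Big(\bigotimes_{i,j}V_{\nu_{ij}}^\vee\Big)^{\oplus v_g(\nu)},$$
where all $\nu_{ij}$ have level at most $1$. Together with \eqref{hom} and Lemma \ref{ground}, this gives (2).

Let $G=SL_r$. The weights of level at most $1$ correspond to $\Lambda^a\C^r$ with $0\le a<r$. If $r$ divides $\sum|\lambda_i|$, then every $\nu$ contributing to the sum has $v_g(\nu)=r^g$. So it remains to compute the multiplicity of $V_\lambda$ in $\big(\bigoplus_{a<r}\Lambda^a\C^r\big)^{\otimes m}$, for a partition $\lambda$ with first part $m$ and fewer than $r$ parts. By skew Howe duality
$$\Lambda(\C^r\otimes\C^m)=\bigoplus_\kappa S_\kappa(\C^r)\otimes S_{\kappa'}(\C^m),$$
where $\kappa$ runs through the partitions in the $r\times m$ rectangle. The only such $\kappa$ with $S_\kappa(\C^r)\cong V_\lambda$ as $SL_r$-modules is $\lambda$. All weights of $S_{\lambda'}(\C^m)$ have entries smaller than $r$, so the factors $\Lambda^r\C^r$ do not contribute. The multiplicity is therefore $\dim S_{\lambda'}(\C^m)$, and (3) follows.\qed

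\end{document}
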